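\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\mA{\mathcal A}\newcommand\mK{\mathcal K}\newcommand\mH{\mathcal H}
\newcommand\bF{\overline F}\newcommand\adj{\operatorname{adj}}
\newcommand\bep{\begin{IEEEproof}}\newcommand\eep{\end{IEEEproof}}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}\newtheorem{corollary}{Corollary}
\newtheorem*{theorem*}{Theorem}

\begin{document}
\title{Large arcs, subfields and deep holes of Reed-Solomon codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deep holes of two-dimensional Reed-Solomon codes are plane arcs. We study arcs in $PG(2,q)$ with at least $(1-c)q+2$ points, where $c>0$ is an absolute constant and the characteristic $p$ is at least $17$. We show that such an arc lies on a conic unless a proper subfield of $GF(q)$ accounts for it. For $q=p^2$ this classifies all these arcs. For $q=p^h$ with $h$ prime, an arc not lying on a conic has at most $q+2-c'q/p$ points, with $c'>0$ absolute. The earlier bounds were of the form $q-O(\sqrt{pq})$. We deduce results on MDS codes and deep holes in all dimensions.
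\end{abstract}

\section{Introduction}
A received word is a deep hole of a code if no word lies farther from the code. Kaipa \cite{Ka} identified the deep holes of an $[n,k]_q$ RS (Reed-Solomon) code, $n\le q$, with the MDS extensions of its dual by one digit. He classified them for $k\ge\lfloor (q-1)/2\rfloor$ and left smaller dimensions open. For $n=q$, the Cheng-Murray conjecture \cite{CM} has since been proved by Fang \cite{Fa}, and for large $q$ also by Chen and Huang \cite{CH}.

When $k=2$, a deep hole is an arc of $n+1$ points in $PG(2,q)$. For $n=q$ odd, the classification is equivalent to Segre's theorem that ovals are conics \cite[Proposition 2]{Ka}. For shorter codes we meet another question of Segre \cite{Se}: how large must an arc be before it has to lie on a conic? The main known answers are the following.

\begin{theorem*}
Let $q$ be a power of an odd prime $p$. An arc in $PG(2,q)$ that is not contained in a conic has size at most:
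\begin{enumerate}
\item $\frac{44}{45}q+O(1)$ if $q=p$ (Voloch \cite{V1});
\item $q-\frac14\sqrt{pq}+O(p)$ if $q$ is not a square (Voloch \cite{V2});
\item $q-\frac12\sqrt q+O(1)$ if $p\ge5$ (Hirschfeld and Korchm\'aros \cite{HK});
\item $q-\sqrt q+\sqrt q/p+O(1)$ if $q$ is a square (Ball and Lavrauw \cite{BL}).
\end{enumerate}
\end{theorem*}

For square $q>9$, the orbits of the subgroup of order $q-\sqrt q+1$ of a Singer group are complete arcs \cite{Ke,FHT,BS}. We call them \emph{Kestenband arcs}. Thus a bound as strong as 1) cannot hold in every field. Our main result says that any failure must come from a subfield.

\begin{theorem}\label{main}
There are absolute constants $c,c_1>0$ with the following property. Let $q$ be a power of a prime $p\ge17$, and let $\mA$ be an arc of $q+2-\tau$ points in $PG(2,q)$, where $\tau\le cq$. Then one of the following holds:
\begin{enumerate}
\item $\mA$ is contained in a conic;
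\item $q$ is a square and $\mA$ is contained in a Kestenband arc;
\item $q=\nu^m$ for integers $m\ge3$ and $\nu\ge2c_1$, and $\tau\ge q/\nu-c_1q/\nu^2$.
\end{enumerate}
\end{theorem}

For $q=p^h$ with $h>1$, let $\ell$ be the least prime factor of $h$, and put $\delta(q)=\min\{cq,\frac12q^{1-1/\ell}\}$. Put $\delta(p)=cp$.

\begin{corollary}\label{cor}
Let $p\ge17$. An arc in $PG(2,q)$ with more than $q+2-\delta(q)$ points lies on a conic. If $q=p^2$, every arc with at least $(1-c)q+2$ points lies in a conic or in a Kestenband arc.
\end{corollary}

In particular, if $p$ is fixed and $h$ is prime, an arc that is not contained in a conic falls short of $q$ points by a constant proportion. For codes we obtain:

\begin{theorem}\label{codes}
Let $p\ge17$.
\begin{enumerate}
\item Every $[N,K]_q$ MDS code with $K\ge3$ and $N-K>q-1-\delta(q)$ is a generalized RS (GRS) code.
\item Let $\mathcal C$ be an $[n,k]_q$ RS code with evaluation set $\mathcal D\subset GF(q)$, where $k\ge2$ and $n-k>q-1-\delta(q)$. Up to nonzero scalars and addition of codewords, its deep holes are the evaluations of $X^k$ and of $1/(X-\xi)$, $\xi\in GF(q)\setminus\mathcal D$.
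\end{enumerate}
\end{theorem}

Like \cite{V1,V2,HK}, we start from Segre's envelope of tangents and the St\"ohr-Voloch bound \cite{SV}. That bound shows that the envelope is nonclassical for conics, a step due to Voloch and to Hirschfeld and Korchm\'aros. Our new tool is a differential equation for the envelope that holds on the whole plane (Section \ref{env}). In Section \ref{con} it shows that the envelope lies on a conic whose coefficients are $\nu$-th powers, where $\nu$ is a power of $p$. In Section \ref{sub} we prove that $GF(\nu)$ is a subfield. There we count lines by a version of the extactic curve (see \cite{Pe}), and use a descent in the spirit of the theorem on directions determined by a function \cite{BBBSS,Ba}. Section \ref{sq} treats the case $\nu=\sqrt q$.

\section{Notation}
Let $F=GF(q)$, with algebraic closure $\bF$. Throughout, $p\ge17$, and $\mA$ is an arc of $n=q+2-\tau$ points with $\tau\le cq$. (The letter $n$ denotes a code length only in Theorem \ref{codes}.) The constant $c$ is sufficiently small, and all implied constants are absolute. Since $q$ is odd, $\tau\ge1$, so $q\ge1/c$ is large.

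We work in the dual plane, with coordinates $x=(x_0,x_1,x_2)$. Fix a vector in $F^3$ for each $a\in\mA$. Put $\ell_a=a\cdot x$, and let $L_a$ be the line $\ell_a=0$. No three of these lines are concurrent.

A superscript $(\nu)$ on a vector or matrix denotes the entrywise $\nu$-th power. We put
\[ z=x^{(q)},\qquad \theta=z_0\partial_0+z_1\partial_1+z_2\partial_2 .\]
The derivation $\theta$ kills $p$-th powers and the vector $x\times z$, and it commutes with each $\partial_i$. A rational function killed by all the $\partial_i$ is a $p$-th power.

For a symmetric matrix $S$, write $S(\xi,\eta)=\xi^TS\eta$ and $S(\xi)=S(\xi,\xi)$. An array of forms of equal degree is \emph{primitive} if its entries have no common factor.

The group $SL(3,q)$ preserves $\theta$ and the cross product. So, given a rational point $y\in L_a$, we may use \emph{adapted coordinates}: $a=(0,0,1)$, $y=(1,0,0)$ and $x=(1,u,v)$.

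\section{Deep holes and plane arcs}
Corollary \ref{cor} follows at once from Theorem \ref{main}. Indeed, in cases 2) and 3) we have $\tau\ge q/(2\nu)$, where $GF(\nu)$ is a proper subfield.

\bep \emph{(of Theorem \ref{codes})} Let $[I\,|\,A]$ generate the MDS code. By \cite{RL}, the code is GRS (with $\infty$ allowed as an evaluation point) if and only if the matrix $(1/A_{ij})$ has rank at most two. Any three rows of $[I\,|\,A]$ define a plane arc of size $N-K+3>q+2-\delta(q)$. This arc lies on a conic, so the corresponding three rows of $(1/A_{ij})$ are dependent. This proves 1).

By \cite[Proposition 1]{Ka}, appending the syndrome of a deep hole to a parity check matrix of $\mathcal C$ gives an $[n+1,n-k]$ MDS code. Its dual is GRS by 1), so it is GRS too. A rational normal curve in $PG(n-k-1,q)$ is determined by $n-k+2\le n$ of its points. Hence the syndrome lies on the standard curve. By \cite[Section III]{Ka}, the points of this curve outside $\mathcal D$ give exactly the listed words, and these words are deep holes.
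\eep

\section{A differential equation for the envelope}\label{env}
Let $P=\prod_a\ell_a$. On $L_a$ we have $x\times z=M_a(x)\,a$, where $M_a$ is a binary form whose $q+1$ zeros are the rational points of $L_a$. In adapted coordinates, $M_a=u^q-u$. If $y\in L_a$ is rational and $a\cdot w=0$, then
\begin{equation}\label{dM} dM_a(w)\,a=-y\times w\quad\text{at }y.\end{equation}

We first recall Segre's construction. The form $\tilde\alpha_a=M_a\ell_a/P$ on $L_a$ has degree $\tau$, and its simple zeros are the tangents of $\mA$ at $a$. By \eqref{dM}, at the vertex $a\times b$ we have $M_a/\ell_b=1$ along $L_a$ and $M_b/\ell_a=-1$ along $L_b$. Therefore
\begin{equation}\label{segre}\tilde\alpha_a=-\tilde\alpha_b\ne0\quad\text{at }L_a\cap L_b.\end{equation}
So the squares $\tilde\alpha_a^2$ glue to a section of $\mathcal O(2\tau)$ on the nodal curve $P=0$. Since $H^1(\mathbb P^2,\mathcal O(j))=0$ for all $j$, this section extends to a form on the plane, the \emph{envelope}.

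Write the envelope as $\varphi\chi^2$, where $\varphi$ is squarefree of degree $2t$. Then $t\le\tau$. Also $t\ge1$. Otherwise, after rescaling $\chi$, we would have $\tilde\alpha_a=\pm\chi$ on each $L_a$, and \eqref{segre} would fail for some pair among any three lines.

Put $\Pi=P\chi$. On $L_a$ put $\alpha=\tilde\alpha_a/\chi$, so that
\begin{equation}\label{line}\varphi=\alpha^2,\qquad \alpha\cdot(\Pi/\ell_a)=M_a\qquad\text{on }L_a.\end{equation}
The form $\Pi$ is squarefree, coprime to $\varphi$, and of degree $q+2-t$. The form $\alpha$ has $t$ simple rational zeros, none of which lies on another component of $\Pi$.

The geometric form of our result is the following.

\begin{theorem}\label{geom}
If $\mA$ is not contained in a conic, then $GF(q)$ has a proper subfield $GF(\nu)$, with $\nu\ge1/(3c)$, such that $t=q/\nu+O(q/\nu^2)$.
\end{theorem}

\begin{lemma}\label{ode}
There is a form $\Psi$ of degree $3t-3$ such that $U=1/(\Pi\sqrt\varphi)$ satisfies
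\[\theta U=\Psi\varphi^{-3/2}.\]
\end{lemma}
\bep We claim that on every component $\Gamma$ of $\Pi=0$,
\begin{equation}\label{leaf}(x\times z)^{\otimes2}=\varphi\,(\nabla\Pi)^{\otimes2}.\end{equation}
For $\Gamma=L_a$ this is \eqref{line}.

Let $\Gamma$ be a component of $\chi=0$. It meets the lines transversally, in $n\deg\Gamma$ distinct rational points, so $(x\times z)/P$ is regular on $\Gamma$. Let $y\in\Gamma\cap L_a$. Choose vectors $w$ along $\Gamma$ and $w'$ along $L_a$, and put $P_a=P/\ell_a$. The value of $(x\times z)/P$ at $y$ is $-(y\times w)/((a\cdot w)P_a)$. We have $y\times w=\mu\nabla\chi$ for some $\mu$. By \eqref{dM} and \eqref{line},
\[\mu\,d\chi(w')=\det(y,w,w')=(a\cdot w)\,dM_a(w')=(a\cdot w)\,\alpha P_a\,d\chi(w').\]
Hence that value is $-\alpha\nabla\chi$. So $((x\times z)/P)^{\otimes2}-\varphi(\nabla\chi)^{\otimes2}$, which has degree $2\tau-2<n$, vanishes at $n\deg\Gamma$ points of $\Gamma$. By B\'ezout's theorem it vanishes on $\Gamma$. This proves \eqref{leaf}.

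Contracting \eqref{leaf} with $z$ shows that $\theta\Pi=\Lambda\Pi$ for a form $\Lambda$. Thus $\theta$ acts on each $\Gamma$, and $\theta\nabla\Pi=\Lambda\nabla\Pi$ there. Applying $\theta$ to \eqref{leaf} gives $\theta\varphi+2\Lambda\varphi=0$ on $\Gamma$. So we may define $\Psi$ by
\begin{equation}\label{Psi}\theta\varphi+2\Lambda\varphi=-2\Pi\Psi,\end{equation}
which is the required equation.
\eep

Call a point \emph{good} if it lies on some $L_a$ and is a smooth point of the curve $\varphi=0$. Such a point is rational, and $L_a$ is a tangent there with contact exactly two. Call $L_a$ \emph{good} if it contains a good point. The curve has at most $2t^2$ singular points, so all but at most $2t$ of the lines are good.

\begin{lemma}\label{sv}
A component $\Gamma$ of $\varphi=0$ of degree $d$ has at least $0.45qd$ good points. At each of them, $\Gamma$ has a local equation
\[\tilde Q=\textstyle\sum c_{ij}^p\,x_ix_j,\]
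where the $c_{ij}$ are regular functions and $(c_{ij})$ is an invertible symmetric matrix.
\end{lemma}
\bep At most $2td$ singular points of $\varphi=0$ lie on $\Gamma$. So $\Gamma$ has at least $(n-4t)d/2\ge0.45qd$ good points. In particular $d\ge2$, and $\Gamma$ is defined over $F$. The case $d=2$ is clear, so let $d\ge3$.

Suppose the six quadratic monomials have nonzero Wronskian on $\Gamma$. Then the linear system of conics has orders $0,\dots,5$, and its Frobenius orders have sum at most $15$. The St\"ohr-Voloch theorem \cite[Theorem 2.13]{SV} bounds the number of smooth rational points by
\[\tfrac15\big(15\,d(d-3)+2d(q+5)\big)<0.45qd,\]
a contradiction. So the monomials are linearly dependent over $\bF(\Gamma)^p$.

At a good point $y$, scale this relation so that its coefficients are regular and not all zero at $y$, and lift their $p$-th roots to the plane. This gives a form $\tilde Q$ vanishing on $\Gamma$. Freezing its coefficients at $y$ gives a conic with contact at least $p$ with $\Gamma$. Lines have contact at most two at $y$, so this conic is nonsingular. Hence $\tilde Q$ is a local equation.
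\eep

\section{A conic with $\nu$-th power coefficients}\label{con}
Lemma \ref{sv} concerns only the curve $\varphi=0$. We now obtain an identity on the whole plane. Put
\[f=\varphi\Psi^{-2/3},\qquad \mH=\det(\tfrac12\partial_i\partial_jf)+1.\]
We shall see that $\Psi\ne0$ at every good point. The function $f$ is homogeneous of degree $2$, and $\mH$ is a form of degree at most $24t$ divided by $\Psi^8$.

\begin{proposition}\label{pde}
All third partial derivatives of $f$ vanish, and $\mH=0$.
\end{proposition}
\bep \emph{Step 1: expansion at a good point.} Let $y$ be a good point of a component $\Gamma$. Use adapted coordinates, and give $u$ weight $1$ and $v$ weight $2$. Scale $\tilde Q$ so that freezing its coefficients at $y$ gives
\[Q_y=u^2+\lambda v+\lambda'uv+\lambda''v^2,\qquad \lambda\ne0,\qquad\det Q_y=-\lambda^2/4.\]
Then $\tilde Q-Q_y$ has weight at least $p$. Let $Q_0=u^2+\lambda v$ and $\mathcal E=u\partial_u+v\partial_v$. We expand all functions in $\bF((u))((v))$.

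Since $U$ has degree $-q-2$,
\begin{equation}\label{th}\theta U=-(2+\mathcal E)U+(u^q\partial_u+v^q\partial_v)U.\end{equation}
By \eqref{line}, the lowest weight part of $U$ is $-1/(v\sqrt{Q_0})$, of weight $-3$. Differentiation gives
\begin{equation}\label{ex}(2+\mathcal E)\frac1{v\sqrt{Q_y}}=\frac\lambda2\,Q_y^{-3/2},\end{equation}
and the same holds with $Q_0$ in place of $Q_y$. So the lowest weight part of $\Psi\varphi^{-3/2}=\theta U$ is $\frac\lambda2Q_0^{-3/2}$. Hence $\Psi(y)\ne0$, and the regular function
\[g=-\Psi^2(\tilde Q/\varphi)^3/\det\tilde Q\]
satisfies $g(y)=1$.

Suppose $g=1+\gamma\tilde Q^i$, with $\gamma$ regular at $y$ and $0\le i\le7$. We claim that $\gamma(y)=0$. For $i=0$ we have just proved this. For $i\ge1$, since $p-2>14$,
\[\theta U=\tfrac\lambda2Q_y^{-3/2}+\tfrac\lambda4\gamma(y)\,Q_0^{\,i-3/2}+(\text{terms of weight}>2i-3).\]
Consider the monomial $u^{-2i-1}v^{2i-1}$, of weight $2i-3$. It is killed by $2+\mathcal E$, so by \eqref{ex} it does not occur in $Q_y^{-3/2}$. It does not occur in $\theta U$ either, because the last term of \eqref{th} has weight at least $q-4>11$. Its coefficient in $Q_0^{\,i-3/2}$ is $\binom{i-3/2}{2i-1}\lambda^{2i-1}$. This binomial coefficient involves only primes at most $13$, so it is nonzero in $F$. The claim follows.

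\emph{Step 2: from good points to the curve.} Near $y$ we have $f=\kappa g^{-1/3}\tilde Q$, where $\kappa^3=-1/\det\tilde Q$ and $d\kappa=0$. On $\Gamma$ this gives $\mH=1-1/g$.

Now let $i\ge1$, and let $\epsilon$ be regular and homogeneous of degree $-2i$. Then
\[\det\tfrac12\partial^2(\tilde Q+\epsilon\tilde Q^{i+1})\equiv\det\tilde Q\cdot\big(1+(i+1)(3-2i)\epsilon\tilde Q^i\big)\pmod{\tilde Q^{i+1}}.\]
To see this, let $\Delta$ be the Laplacian of $\tilde Q$ and expand the determinant. Relative to $\det\tilde Q$, the linear term is $\frac12\Delta(\epsilon\tilde Q^{i+1})$, which Euler's relation evaluates as stated. The other terms are divisible by $\tilde Q^{i+1}$. (For $i=1$, use that $\frac12\partial^2(\epsilon\tilde Q^2)$ takes the value $\epsilon\tilde Q^2$ at $x$.)

The factor $(i+1)(3-2i)$ is nonzero for $1\le i\le7$. So $\mH$ and $g-1$ have the same order along $\Gamma$ if either order is at most $7$.

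Suppose this order is $i\le7$. Divide the numerator of $\mH$ by the $i$-th power of the equation of $\Gamma$. The quotient has degree at most $24t$ and is not zero on $\Gamma$. But by Step 1 it vanishes at all the good points of $\Gamma$, of which there are at least $0.45q\deg\Gamma$. This contradicts B\'ezout's theorem. So both orders are at least $8$.

\emph{Step 3: from the curve to the plane.} We now have $f\equiv\kappa\tilde Q\pmod{\tilde Q^9}$, and the third derivatives of $\kappa\tilde Q$ are zero. So each third derivative of $f$ vanishes to order at least $6$ along every component of $\varphi$. It equals $\Psi^{-11/3}$ times a form of degree less than $11t$. This form is divisible by $\varphi^6$, which has degree $12t$, so it is zero.

It follows that $d\mH=0$, so $\mH$ is a $p$-th power. Its numerator is then divisible by $\varphi^p$, and $2pt>24t$. Hence $\mH=0$.
\eep

By Proposition \ref{pde}, the ratios of the entries of $\frac12\partial^2f$ are $p$-th powers. If they are not all constant, let $\nu\ge p$ be the largest power of $p$ for which they are all $\nu$-th powers. If they are constant, take $\nu=p$. Then $\frac12\partial^2f=\kappa S^{(\nu)}$, where $d\kappa=0$ and $S$ is a primitive symmetric matrix of forms of some degree $e$. Put
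\[Q=S^{(\nu)}(x),\qquad D=\det S.\]
Euler's relation gives $f=\kappa Q$, and $\mH=0$ gives $\kappa^3=-D^{-\nu}$. Comparing orders modulo $p$ shows that $\varphi$ divides $Q$. Writing $Q=\varphi X$, we obtain
\begin{equation}\label{D}D^\nu=-\Psi^2X^3.\end{equation}

If $e=0$, then $\varphi=0$ is a nonsingular conic touching every $L_a$, so $\mA$ lies on the dual conic. \emph{From now on we assume $e\ge1$.} Then the ratios of the entries of $S$ are not all $p$-th powers.

The matrix $\frac12\partial^2Q=S^{(\nu)}$ is primitive, so no factor of $Q$ has multiplicity greater than two. By \eqref{D}, $\deg X\le6e$. Since $\nu e+2=2t+\deg X$, we get
\begin{equation}\label{e}t\le\tfrac12\nu e+1\le t+3e,\qquad e\le4t/\nu.\end{equation}
In particular $\nu<q$. Put $q'=q/\nu$, so that $e\le4cq'$.

At a good point, $\kappa S^{(\nu)}$ is regular. Since $S$ is primitive, $D\ne0$ there, and so $X\ne0$ there.

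For $a\in\mA$, let $a'=a^{(1/\nu)}$. The binary form obtained by restricting $S^{(\nu)}$ to $L_a$ has discriminant $((\adj S)(a'))^\nu$, up to a constant. At each of the $t$ zeros of $\alpha$, the function $Q|_{L_a}$ has a double zero. Its coefficients are constant to first order, so the discriminant vanishes there. Since $2e<t$,
\begin{equation}\label{null}(\adj S)(a')=0\quad\text{identically on }L_a.\end{equation}

\section{The subfield}\label{sub}
We first show that $\adj S$ has a large common factor. This will make our count of the lines $L_a$ sharp. Put
\[B=S^{(\nu)}(x,z),\qquad R=S^{(\nu)}(z),\qquad V=-\Psi X\Pi,\qquad Y=B-V.\]

\begin{lemma}\label{square}
$Y^2=QR$.
\end{lemma}
\bep We have $\theta Q=2B$, $\theta B=R$ and $\theta R=0$. By \eqref{Psi}, $\theta Q\equiv2V\pmod\varphi$, so $\varphi$ divides $Y$.

By \eqref{D}, $V^2Q=-D^\nu/U^2$. Lemma \ref{ode} then gives
\[\theta(V^2Q)/(V^2Q)=2V/Q,\qquad\text{and hence}\qquad\theta V=-VY/Q.\]
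For $\Omega=Y^2-QR$, it follows that $\theta\Omega=2V\Omega/Q$. So $\theta$ kills $J=\Omega/(\Pi^2\varphi)$.

We claim that $\ell_a^2$ divides $\Omega$ when $L_a$ is good. Use adapted coordinates at a good point $y\in L_a$, and work modulo $v^2$. By \eqref{null},
\[Q\equiv\rho A^2+2vE.\]
Here $A$ and $E$ are linear in $u$, and both $\rho$ and their coefficients are $\nu$-th powers of functions of $u$ that are regular at $0$. Moreover $\rho(0)E(0)\ne0$, and $A$ has a simple zero at $0$. Let $A^*,E^*$ be the same linear functions evaluated at $u^q$. Then $A^*$ vanishes to order at least $\nu$ at $0$, and
\[B\equiv\rho AA^*+vE^*,\qquad R\equiv\rho A^{*2}.\]
Write $AE^*-A^*E=(u^q-u)\eta$. On $L_a$ we have $D^\nu=-\rho\eta^2$ and $\alpha^2X=\rho A^2$. Put $V\equiv vV_1$. The identity $V^2=-D^\nu\Pi^2/X$, together with \eqref{line}, gives
\[V_1=\pm(AE^*-A^*E)/A.\]

To determine the sign, note that $\varphi$ divides $Y$ and that $Y|_{L_a}$ vanishes to order greater than two at $y$. So $Y/\varphi$ vanishes at $y$, and $Y$ has no linear term there. Thus $V_1(0)=E(0)$, and the sign is $+$. Finally,
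\[\Omega\equiv2v\rho A^*\,(AE^*-A^*E-AV_1)=0,\]
which proves the claim.

So the numerator and denominator of $J$ have degree $O(\tau)$. Clearing denominators in $\theta J=0$ gives $\sum x_i^qN_i=0$, with forms $N_i$ of degree $O(\tau)<q$. Hence every $N_i$ is zero, that is, $dJ=0$. But $J$ is homogeneous of degree $2\nu e-2$, which is not divisible by $p$. By Euler's relation, $J=0$.
\eep

\begin{lemma}\label{dual}
We have $\adj S=G\cdot T$, where $G$ is a form with $G^2=D$ and $T$ is a primitive matrix of degree $e/2$. Moreover $\adj T=S$.
\end{lemma}
\bep Let $G$ be the greatest common divisor of the entries of $\adj S$, and write $\adj S=GT$. Since $G^2\adj T=DS$ and $S$ is primitive, $G^2$ divides $D$. It suffices to show that $D/G^2$ is constant, for we may then rescale $G$.

By Lemma \ref{square}, $\Psi X$ divides
\[QR-B^2=G^\nu\,T^{(\nu)}(x\times z).\]
Suppose that $D/G^2$ vanishes on an irreducible curve $\Gamma$. We have $(\Psi X)^2=-D^\nu/X$, and $X$ has order at most $2$ along $\Gamma$. So $T^{(\nu)}(x\times z)$ has order at least $(\nu-2)/2\ge3$ along $\Gamma$. Taking second derivatives, we find that $T^{(\nu)}(\xi\times z)=0$ on $\Gamma$ for every vector $\xi$.

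Thus, over $\bF(\Gamma)$, the nonzero quadratic form $T(\xi)$ is divisible by the linear form $x^{(q')}\cdot\xi$. Apply Gauss's lemma at each place of $\Gamma$ and sum over the places. This gives $q'\deg\Gamma\le\deg T\cdot\deg\Gamma$. So $q'\le2e$, contrary to $e\le4cq'$.
\eep

\begin{lemma}\label{count}
We have $\nu\ge1/(3c)$ and $t\ge(1-O(c))q'$.
\end{lemma}
\bep Let $N(\xi)$ be the vector with entries $(\partial_iT)(\xi)$. Let $N^{(\nu)}$ be obtained from it by raising its coefficients to the power $\nu$. If $L_a$ is good, then $G$ is not zero on it, so $T(a')=0$ on $L_a$ by \eqref{null}. Hence $N(a')\times a=0$ on $L_a$.

Choose coordinates in which $x_2=0$ is none of the lines $L_a$. Put $b=x\times(\xi_0,\xi_1,0)$. For a constant vector $w$, consider the binary forms in $(\xi_0,\xi_1)$
\[T^{(\nu)}(b)\qquad\text{and}\qquad\det\big(w,\ b^{(\nu)},\ N^{(\nu)}(b)\big).\]
They have degrees $2$ and $\nu+2$, and the coefficients of each have degree $\frac12\nu e+2$ in $x$. Their resultant has degree $(\nu+4)(\frac12\nu e+2)$. It vanishes on every good line $L_a$, because $b=a$ is a common root there.

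We show that the resultant is nonzero for some $w$. Suppose it is not. The discriminant of the first form is $Q$ times a square, and $Q$ is not a square. So its roots $b,\bar b$ are distinct and conjugate over the function field of the plane. Let $\mathbb K$ be the separable quadratic extension that they generate. By assumption, $b'=b^{(1/\nu)}$ satisfies $T(b')=0$ and $N(b')\times b=0$.

The point $b$ is not a $p$-th power, since otherwise differentiating $x\cdot b=0$ would give $b=0$. So $b'$ is a point of degree at least $p>4$ on the nonsingular conic $T(\xi)=0$ over $\mathbb K$. The quadratic forms $N(\xi)\times b$ vanish at $b'$, and therefore on the whole conic. The same holds with $\bar b$ in place of $b$. So $N$ vanishes on the conic, and each $\partial_iT$ is proportional to $T$. Then the ratios of the entries of $T$ are $p$-th powers, and so are those of $S=\adj T$. This is a contradiction.

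Consequently $n-2t\le(\nu+4)(\frac12\nu e+2)$. By \eqref{e} and $e\ge1$, this gives
\[(1-3c)q\le(\nu+4)(1+16/\nu)\,t.\]
Since $t\le cq$, both assertions follow.
\eep

\begin{lemma}\label{descent}
There is an absolute constant $\varepsilon>0$ with the following property. Let $\nu\ge10/\varepsilon$ and $s$ be powers of $p$. Let $W_0,W_1$ be coprime binary forms of degree $d\ge1$ such that
\[W_0x_0^s+W_1x_1^s=\varrho\,(W_0^\nu x_0+W_1^\nu x_1),\]
where $\varrho$ is a quotient of forms of degree at most $\varepsilon s$. Then $s$ is a positive power of $\nu$, and $s=\nu d+O(d)$.
\end{lemma}
\bep We prove a more general statement by induction on $s$. Let $W$ be a primitive array of forms of degree $d\ge1$, indexed by $\{0,1\}^r$. Write $W\langle\xi\rangle$ for its contraction with $\xi$ in the first index, and $W[\xi]$ for its contraction in the last index. Fixing the first index gives the two \emph{first slices} of $W$, and fixing the last gives the two \emph{last slices}. Suppose that
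\begin{equation}\label{sys}W\langle x^{(s)}\rangle=\varrho\,W^{(\nu)}[x],\end{equation}
with $\varrho$ as in the statement. If $r\ge2$, suppose also that the last slices are linearly independent over the field of rational functions. Comparing degrees gives $\nu d/2\le s\le2\nu d$. So $s\ge\nu$ and $d\le\varepsilon s$.

Put $Z=W/\varrho$. By \eqref{sys}, $(\partial_j\partial_lZ)\langle x^{(s)}\rangle=0$. The entries of $\partial_j\partial_lZ$ are quotients of forms of degree $O(\varepsilon s)$, whereas $(x_0/x_1)^s$ has degree $s$. So these entries vanish, and $\partial_jZ=Z_j^{(p)}$ for an array $Z_j$ of quotients of forms of degree $O(\varepsilon s/p)$. By \eqref{sys}, $Z_j\langle x^{(s/p)}\rangle$ is the $(\nu/p)$-th power of the $j$-th last slice of $W$.

If $\nu>p$, differentiate this relation. The same comparison of degrees shows that $Z_j$ again consists of $p$-th powers. Repeating, we find that $\partial_jZ$ consists of $\nu$-th powers. Assemble their $\nu$-th roots into one array, with $j$ as a new last index. Write this array as $W'/\delta$, where $W'$ is primitive of degree $d'$.

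The degree of $Z$ is $\nu d+1-s\equiv1\pmod p$, so $Z=\sum_jx_j\partial_jZ$. We obtain
\begin{equation}\label{step}W'\langle x^{(s/\nu)}\rangle=\delta W,\qquad W'^{(\nu)}[x]=\gamma W,\qquad\varrho=\delta^\nu/\gamma.\end{equation}
Here $\delta$ and $\gamma$ are forms, because $W$ is primitive.

The form $\gamma$ is squarefree: at a double root, differentiating the second equation would show that $W'$ vanishes. So each root of $\gamma$ is a zero or a pole of $\varrho$, and $\deg\gamma\le2\varepsilon s\le4\varepsilon\nu d$. Since $\nu d'+1=d+\deg\gamma$, we get $d'<d$. The first slices of $W'$ are therefore independent. Otherwise the primitive array $W$ would be proportional to one of them, forcing $d\le d'$.

The last slices of $W'$ are also independent. For $r=1$ this is the same assertion, since $W'$ is a $2\times2$ matrix. For $r\ge2$, dependence would make $W$ an array of $p$-th powers. By \eqref{sys}, $W^{(\nu)}[x]$ would then be proportional to an array of $p$-th powers. Differentiating would show that the last slices of $W$ are dependent, contrary to hypothesis.

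By \eqref{step}, $\delta$ divides every $2\times2$ minor of the first slices of $W'$. The squarefree form $\gamma$ divides every $2\times2$ minor of the last slices. So $\deg\delta,\deg\gamma\le2d'$. Hence $d'\le d/(\nu-2)$, and
\[s=\nu(d+\deg\delta-d')=\nu d+O(d).\]
If $d'=0$, then $d=1$ and $s=\nu$. If $d'\ge1$, then $s/\nu\ge(\nu-3)d'$. In that case $W'$ satisfies \eqref{sys} with $s/\nu$ in place of $s$ and $\delta/\gamma$ in place of $\varrho$. All the hypotheses hold, and the induction is complete.
\eep

\bep \emph{(of Theorem \ref{geom})} Take a good line $L_a$, with equation $x_2=0$. By \eqref{null}, the restriction of $S$ to it has rank one. So on this line,
\[\alpha^2X=Q=\rho^\nu\beta^2,\qquad\beta=W_0^\nu x_0+W_1^\nu x_1,\]
where $W_0,W_1$ are coprime of degree $d$ and $\deg\rho+2d=e$.

Since $\alpha$ is squarefree, $\rho^{\nu-2}$ divides the restriction of $X$, which is nonzero. Thus $\deg\rho\le6e/(\nu-2)$. In particular $d\ge1$, and $t=\nu d+O(e)$ by \eqref{e}.

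At least $t-\deg\rho$ zeros of $\alpha$ are zeros of $\beta$. They are rational, so they are also zeros of
\[\beta^*=W_0x_0^{q'}+W_1x_1^{q'},\]
because $(\beta^*)^\nu=\beta$ at rational vectors. Also $\beta^*\ne0$, since $d<q'$.

Cancel these common zeros in $\beta^*/\beta$. By Lemma \ref{count} and $e\le4cq'$, the remaining numerator and denominator have degree $O(cq')$. So Lemma \ref{descent} applies with $s=q'$. It shows that $q=\nu^m$ with $m\ge2$, and that $q'=\nu d+O(d)$. Therefore $t=q'+O(e)$, and $e\le4t/\nu$ gives $t=q/\nu+O(q/\nu^2)$.
\eep

\section{The case $q=\nu^2$}\label{sq}
\bep \emph{(of Theorem \ref{main})} Suppose that $\mA$ is not contained in a conic. If $m\ge3$ in the preceding proof, then $\tau\ge t$ gives case 3). So let $q=\nu^2$.

Now $t=\nu+O(1)$, so $e=2$ by \eqref{e}. Thus $T(\xi)=x\cdot\omega(\xi)$, where $\omega$ is a triple of quadratic forms in $\xi$. These have no common factor, because $\det T\ne0$. Also $a'=a^{(\nu)}$.

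By \eqref{null}, $\omega(a')\times a=0$ unless $\ell_a$ divides the cubic $G$. The triple $\omega$ has at most four base points. So the set $\mA_0$ of points $a\in\mA$ with
\[\omega(a^{(\nu)})=a\quad\text{projectively}\]
contains all but at most seven points of $\mA$.

This equation, of degree $2\nu+1$, cannot hold identically on a curve, because its left side is a $p$-th power. Hence a curve of degree at most five contains only $O(\nu)$ points of $\mA_0$.

Let $\bar\omega$ be obtained by raising the coefficients of $\omega$ to the power $\nu$. Then $\bar\omega(a)=a^{(\nu)}$ on $\mA_0$, so $\omega\circ\bar\omega$ fixes $\mA_0$ pointwise. Its fixed points are defined by quintics, so it is the identity. Thus $\bar\omega$ is a quadratic Cremona transformation with inverse $\omega$. Raising coefficients to the power $\nu$ once more gives $\bar{\bar\omega}=\omega$ as rational maps.

The map $\bar\omega$ takes the pencil of lines through each proper base point $o$ to the pencil through a base point of $\omega$. The latter point is $(o^*)^{(\nu)}$ for a base point $o^*$ of $\bar\omega$. The permutation $o\mapsto o^*$ has no fixed point. Indeed, at a fixed point a parameter $\zeta$ of the pencil would satisfy $\zeta^\nu=\mu(\zeta)$ on $\mA_0$, with $\mu$ fractional linear. Then $\nu+1$ lines would cover $\mA_0$, which is impossible for an arc of this size.

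If $\bar\omega$ had an infinitely near base point, the unique proper base point beneath it would be fixed by this permutation. So there are three proper base points, and they are permuted cyclically. Take them as the coordinate points, with coordinates $\xi_0,\xi_1,\xi_2$ over $\bF$. In a suitable order, the equation $\bar\omega(a)=a^{(\nu)}$ says that
\[(\xi_0\xi_1^\nu:\xi_1\xi_2^\nu:\xi_2\xi_0^\nu)\]
is constant on the points of $\mA_0$ off the coordinate triangle. The solutions form one orbit $\mK$ of the cyclic group
\[H=\{\operatorname{diag}(1,\eta,\eta^\nu):\eta^{\nu^2-\nu+1}=1\}.\]

Now $|\mA\cap\mK|\ge n-13>|\mK|/2+4$. So each element of $H$ maps at least four points of $\mA$ to points of $\mA$, and $H\subset PGL(3,q)$. A generator of $H$ has three distinct eigenvalues, and its order $q-\sqrt q+1$ does not divide $q^2-1$. Hence its fixed points are conjugate over $GF(q^3)$. So $H$ lies in a Singer group, and $\mK$ is a Kestenband arc.

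Finally, suppose $b\in\mA\setminus\mK$. The envelope of $\mK$ has degree $2\sqrt q+2$. It does not contain $L_b$, because $\mK$ is complete. So $b$ lies on at most $2\sqrt q+2$ tangents of $\mK$, and hence on at least $(q-3\sqrt q-1)/2$ secants. Each of these secants contains a point of $\mK\setminus\mA$. This contradicts $|\mA\cap\mK|\ge n-13$. Therefore $\mA\subset\mK$.
\eep

\section{Conclusion}
In characteristic at least $17$, an arc with at least $(1-c)q+2$ points either lies on a conic or determines a proper subfield $GF(\nu)$. In the second case it falls short of $q$ points by at least about $q/\nu$. For $\nu=\sqrt q$ we have classified these arcs. This yields the deep holes of the RS codes in Theorem \ref{codes}, including those of dimension two.

We have not decided whether case 3) of Theorem \ref{main} is needed, and we know of no arc that requires it. Excluding it would show that conics and Kestenband arcs are the only complete arcs of this size in these characteristics. The hypothesis $p\ge17$ is needed for our proof of Proposition \ref{pde}, and smaller characteristics are not covered. We have not computed the constant $c$.

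\end{document}
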